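# Exponential mixing is equivalent to strong positive recurrence on rank one locally symmetric manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a torsion-free, Zariski dense, discrete group of isometries of a rank one symmetric space, not necessarily finitely generated. We prove that the Gibbs measure of a bounded Hölder potential is finite and exponentially mixing, for the geodesic flow or the frame flow, if and only if the pressure at infinity is smaller than the pressure.

## 1. Introduction

Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space with maximal curvature $-1$. Fix $o\in X$ and put $G=\mathrm{Isom}(X)^\circ$. Then $T^1X=G/M$, and the geodesic flow is right multiplication by $A=\{a_t\}$. Let $\Gamma<G$ be discrete, torsion-free and Zariski dense, with limit set $\Lambda$. The action of $A$ on $\Gamma\backslash G$ is the *frame flow*.

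Let $F$ be a bounded real Hölder function on $\Gamma\backslash G/M$, and write $|\gamma|=d(o,\gamma o)$. The *pressure* $P(F)$ is the critical exponent of
$$\sum_{\gamma\in\Gamma}\exp\Big(\int_o^{\gamma o}F-s|\gamma|\Big).$$
For $B=\bar B(o,R)$, let $\Gamma_R$ be the set of $\gamma$ such that some geodesic segment from $B$ to $\gamma B$ meets $\Gamma B$ only in $B\cup\gamma B$. The *pressure at infinity* $P_\infty(F)$ is the limit, as $R\to\infty$, of the critical exponent of the series restricted to $\Gamma_R$.

The potential is *strongly positively recurrent* (SPR) if $P_\infty(F)<P(F)$ [ST, GST]. For $F=0$ this condition is written $\delta_\infty<\delta$.

Let $m$ denote the Gibbs measure of $F$ [PPS], and also its $M$-invariant lift to $\Gamma\backslash G$. We normalize it when it is finite. For $F=0$ it is the Bowen–Margulis–Sullivan (BMS) measure.

**Theorem 1.** *The following are equivalent.*

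**(a)** *$F$ is SPR.*

**(b)** *$m$ is finite, and for each $\beta\in(0,1]$ there are $C,\kappa>0$ such that for all bounded $\beta$-Hölder functions $\phi,\psi$ on $\Gamma\backslash G$ and all $t\ge0$,*
$$\Big|\int\phi(g)\psi(ga_t)\,dm-m(\phi)m(\psi)\Big|\le Ce^{-\kappa t}\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}.$$

**(c)** *$m$ is finite, and for each compact subset of $\Gamma\backslash G/M$ there are $C,\kappa>0$ and $k$ such that this estimate holds, with $C^k$ norms, for smooth functions supported in that set.*

### Previous results

SPR yields exponential mixing for countable Markov shifts [CyS] and for diffeomorphisms [BCS, LY]. For geodesic flows it was known to give finiteness of $m$, exponential recurrence and uniqueness of equilibrium states [ST, GST, CTW]. To my knowledge, whether it gives exponential mixing was open, even for hyperbolic surfaces and $F=0$.

The known exponential mixing theorems for the BMS measure concern geometrically finite groups.

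| Groups | Geodesic flow | Frame flow |
|---|---|---|
| Convex cocompact | Stoyanov [St] | Sarkar–Winter [SW], Chow–Sarkar [ChS] |
| With cusps, real hyperbolic | Li–Pan [LP] | Li–Pan–Sarkar [LPS] |
| With cusps, any rank one | Khalil [Kh] | Lattices (classical) |

Earlier representation-theoretic results on $\mathbb H^{d+1}$ [MO, EO] require $\delta>d/2$. Uniformity over congruence covers is proved in [Sk]. For general potentials, exponential mixing of geodesic flows is known in settings with compact nonwandering set [D, St, KMNW]. Superpolynomial mixing is known for frame flows of many closed manifolds [PZ].

### What is new

Theorem 1 removes geometric finiteness, allows potentials, and gives the converse. In particular it contains the following.

**Corollary 2.** *The frame flow is exponentially mixing for:*

1. *the BMS measure of every $\Gamma$ with $\delta_\infty<\delta$, whatever the size of $\delta$;*
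2. *the BMS measure of every geometrically finite $\Gamma$, in every rank one geometry;*
3. *every Hölder Gibbs measure of a convex cocompact $\Gamma$;*
4. *the Gibbs measure of every $F$ with $\sup F-\inf F<\delta-\delta_\infty$.*

Infinitely generated examples for (1) are given in [ST]. In (2), $\delta_\infty$ is the largest exponent of a parabolic subgroup, which is less than $\delta$ [ST, DOP, CI]. In (3), $\Gamma_R$ is finite for large $R$. In (4), $P_\infty(F)\le\delta_\infty+\sup F$ and $P(F)\ge\delta+\inf F$.

The rates are not explicit, and metrics that are not locally symmetric are not treated.

### Method

Kelmer, Khalil and Sarkar [KKS], following Avila and Gouëzel [AG], compute the Laplace transform of a correlation function in two ways. Exponential mixing continues it analytically, and this forces a gap in a spectral measure.

We use this idea with the Plancherel decomposition replaced by a decomposition into first returns, which exists for every $\delta$ and every finite Gibbs measure. The law of the return time replaces the spectral measure, and Landau's theorem replaces Stieltjes inversion. The resulting gap is the pressure gap (§8). The same comparison, read in the other direction, proves mixing (§7).

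Two tools are needed. The first is a Markov section for arbitrary $\Gamma$ (§3), inspired by the nice sets of complex dynamics [RL]. The second is a Dolgopyat estimate [D] that needs no doubling property (§6). Its use of large deviations has precedents in [TZ, LPS], and the Lie bracket argument in §5 follows [SW, ChS]. Section 8 is also related to Kendall's renewal theorem and to operator renewal theory [Sg].

## 2. Preliminaries

### Gibbs measures

Put $E(\gamma)=\exp\int_o^{\gamma o}(F-P(F))$. Facts (G1)–(G3) are from [PPS, Chapters 3 and 5], and (G4) is [GST, Theorems 1.4 and 1.6].

**(G1)** In Hopf coordinates, $m$ has a positive, locally Hölder density with respect to $d\mu^+d\mu^-dt$. Here $\mu^\pm$ are finite measures with support $\Lambda$. If $m$ is finite, the geodesic flow is ergodic.

**(G2)** If $x\in\bar B(o,R)$ and $y\in\bar B(\gamma o,R)$, then $|\int_x^y(F-P(F))-\log E(\gamma)|\le C_R$.

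**(G3)** For large $R$, the shadow of $\bar B(\gamma o,R)$ seen from $o$ has $\mu^+$-measure $\asymp_R E(\gamma)$.

**(G4)** SPR implies that $m$ is finite. Conversely, suppose $m$ is finite, and let $K\subset\Gamma\backslash X$ be compact with interior meeting a closed geodesic. Suppose that for some $T_0,\varepsilon>0$, the vectors of $T^1K$ that stay outside $T^1K$ during $[T_0,T]$ have measure $O(e^{-\varepsilon T})$. Then $F$ is SPR.

Every nonempty open subset of $\Lambda$ is Zariski dense in $\partial X$. Indeed, finitely many of its translates cover $\Lambda$, the Zariski closure of $\Lambda$ is $G$-invariant, and $\partial X$ is irreducible.

### Coordinates

The group $L=MA$ is connected. For $l\in Ma_t$ write $t(l)=t$. Let $N^+$ and $N^-$ be the unstable and stable horospherical groups. Their Lie algebras are $\mathfrak n^\pm_1\oplus\mathfrak n^\pm_2$, where $\mathrm{Ad}(a_t)=e^{\mp jt}$ on $\mathfrak n_j^\pm$ and $\mathfrak n_2^\pm=[\mathfrak n_1^\pm,\mathfrak n_1^\pm]$. Let $\mathrm{hor}:N^\pm\to\mathfrak n_1^\pm$ be the abelianization.

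Give $N^\pm$ the left-invariant Carnot–Carathéodory metric $d$ defined by an $M$-invariant inner product on $\mathfrak n_1^\pm$. Let $D^\pm(r)$ be the open ball of radius $r$ about $e$. Conjugation by $l$ multiplies $d$ by $e^{\mp t(l)}$. Locally, $d_{\rm Riem}\lesssim d\lesssim d_{\rm Riem}^{1/2}$.

The groups $N^+$ and $N^-$ are charts for forward and backward endpoints. For $x\in N^+$ and $y\in N^-$, define the boundary actions and a cocycle $c_g(x)\in L$ by
$$gx\in(g\cdot x)\,c_g(x)N^-,\qquad gy\in(g\cdot y)LN^+,\qquad \tau_g(x)=t(c_g(x)).$$
If $gx=(g\cdot x)cn$ and $Z\in\mathfrak n_1^+$, then $\mathrm{Ad}(n)Z\in Z+[\mathrm{hor}\,n,Z]+\mathfrak n^-$. Hence
$$\begin{aligned}g\cdot(x e^{Z})&=(g\cdot x)\exp\big(\mathrm{Ad}(c)Z+O(|Z|^2)\big),\\ c_g(xe^Z)&=c\,\exp\big([\mathrm{hor}\,n,Z]+O(|Z|^2)\big).\end{aligned}\tag{1}$$
In particular, $g$ acts conformally, with factor $e^{-\tau_g(x)}$.

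For $x,y$ near $e$, let $s(x,y)$ be the unique element of $xN^-\cap yLN^+$. It depends smoothly on $(x,y)$, and
$$g\,s(x,y)=s(g\cdot x,g\cdot y)\,c_g(x).\tag{2}$$
We omit the dot for elements of $\Gamma$.

## 3. A Markov section

After conjugating $\Gamma$, assume that the geodesic through $e\in G$ has both endpoints in $\Lambda$ and is not periodic. Then $\Gamma\cap L=\{e\}$.

Choose $r_0$ small enough that elements $g\in\bar D^-(r_0)$ act on $\bar D^+(r_0)$ as 2-Lipschitz maps with $|\tau_g|\le1/3$, and symmetrically. Define
$$\mathcal G=\{\gamma=x_\gamma l_\gamma y_\gamma^{-1}\in\Gamma\smallsetminus\{e\}:\ x_\gamma\in D^+(r_0),\ y_\gamma\in D^-(r_0),\ l_\gamma\in L,\ t(l_\gamma)\ge-1\}.$$
Put $t_\gamma=t(l_\gamma)$ and $\lambda_\gamma=e^{-t_\gamma}$. Then
$$\gamma x=x_\gamma\, l_\gamma(y_\gamma^{-1}\cdot x)l_\gamma^{-1},\qquad c_\gamma(x)=l_\gamma\, c_{y_\gamma^{-1}}(x).\tag{3}$$

Some neighbourhood of the compact set $\{l\in L:|t(l)|\le10\}$ meets $\Gamma$ only in $e$. So for small $r_0$ we have $t_\gamma\ge10$ on $\mathcal G$. Moreover, distinct $\gamma,\gamma'\in\mathcal G$ with $|t_\gamma-t_{\gamma'}|\le5$ satisfy
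$$d(x_\gamma,x_{\gamma'})\ge r_0\lambda_\gamma,\qquad d(y_\gamma,y_{\gamma'})\ge r_0\lambda_\gamma.\tag{4}$$
Indeed, if the first inequality failed, then
$$\gamma^{-1}\gamma'=y_\gamma\,(l_\gamma^{-1}x_\gamma^{-1}x_{\gamma'}l_\gamma)\,(l_\gamma^{-1}l_{\gamma'})\,y_{\gamma'}^{-1}$$
would lie in that neighbourhood. For the second, use $\gamma\gamma'^{-1}$.

Next choose $r\le10^{-6}r_0$ so that, for points of $D^+(3r)\times D^-(3r)$ and $\gamma\in\Gamma$,
$$s(x,y)\,l=\gamma\, s(x',y'),\quad t(l)\ge0\quad\Longrightarrow\quad\gamma\in\mathcal G\cup\{e\}.\tag{5}$$
To see that this is possible, write $\gamma=glg'$ with $g,g'$ near $e$. Decompose $g'$ in $N^+LN^-$ and move its $N^+$ factor to the left of $l$. Decompose the element now on the left, and move its $N^-$ factor to the right. Neither conjugation by $l$ expands, so the outer factors of $\gamma$ are near $e$, uniformly in $l$.

Let $B_\gamma^+$ and $B_\gamma^-$ be the open balls of radius $6r\lambda_\gamma$ about $x_\gamma$ and $y_\gamma$. They contain $\gamma D^+(3r)$ and $\gamma^{-1}D^-(3r)$ respectively.

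**Lemma 3.** *There is an open set $U$ with $D^+(r)\subset U\subset D^+(2r)$ such that:*

1. *each $B_\gamma^+$, $\gamma\in\mathcal G$, is contained in $U$ or disjoint from $U$;*
2. *for each $j$ there are $O(100^j)$-Lipschitz functions $0\le\underline\chi_j\le1_U\le\overline\chi_j\le1$, supported in $\bar D^+(2r)$, with $\mu^+(\overline\chi_j-\underline\chi_j)=O(2^{-j})$.*

*There is a set $V\subset N^-$ with the same properties for $B_\gamma^-$ and $\mu^-$.*

*Proof.* Write $Z^{[s]}$ for the open $s$-neighbourhood of $Z$, and put $s_j=100^{-j}r$. Say that $B_\gamma^+$ has level $j$ if $s_{j+2}<12r\lambda_\gamma\le s_{j+1}$. Every ball has a level $j\ge0$. By (4), balls of level $j$ are at distance at least $s_j$ from one another.

Start with $U_0=D^+(r)$. Given $U_j$, consider two candidates $Z_1,Z_2$. The set $Z_i$ is the union of $U_j^{[is_j/3]}$ and all level $j$ balls at distance less than $s_{j+1}$ from it. Every level $j$ ball lies in $Z_i$ or misses $Z_i^{[s_{j+1}]}$. Also
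$$Z_i^{[s_{j+1}]}\subset U_j^{[(i/3+0.03)s_j]}.$$
Thus the two collars $Z_i^{[s_{j+1}]}\smallsetminus Z_i$ are disjoint subsets of $U_j^{[s_j]}\smallsetminus U_j$. Let $U_{j+1}$ be a candidate whose collar has the smaller $\mu^+$-measure.

Put $U=\bigcup U_j$. For every $j$,
$$U_j^{[s_j/3]}\subset U\subset U_{j+1}^{[s_{j+1}]}\subset U_j^{[0.7s_j]},\qquad \mu^+\big(U_j^{[s_j]}\smallsetminus U_j\big)=O(2^{-j}).$$
This gives the first assertion. For the second, take piecewise linear functions of the distance to $U_j$. ∎

Consider the section $\Sigma=\{\Gamma s(x,y)M:(x,y)\in U\times V\}$, and put
$$S=\{\gamma\in\mathcal G:B_\gamma^+\subset U,\ B_\gamma^-\subset V\}.$$
By (5), the section is embedded and its return times are at least 9. The same holds with $U\times V$ replaced by $D^+(3r)\times D^-(3r)$. By (2), (5) and Lemma 3, the returns to $\Sigma$ are exactly
$$(wx,y)\longmapsto(x,w^{-1}y)\ \text{ at time }\tau_w(x),\qquad w\in S,\ x\in U,\ y\in V.\tag{6}$$

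Composing returns shows that $S$ is a semigroup. Let $\mathcal A$ be its set of indecomposable elements. If a return by $w$ is preceded by a return by $w'$, then $w'^{-1}w\in S$. So first returns correspond exactly to elements of $\mathcal A$.

It follows that $S$ is free on $\mathcal A$, that the sets $\gamma U$ ($\gamma\in\mathcal A$) are disjoint, and that so are the sets $\gamma^{-1}V$. We call elements of $\mathcal A$ letters and elements of $S$ words. By (3), for $w\in\mathcal A^n$,
$$d(wx,wx')\le2\lambda_wd(x,x'),\quad|\tau_w-t_w|\le\tfrac13,\quad|t_{ww'}-t_w-t_{w'}|\le1,\quad t_w\ge9n.\tag{7}$$

Each condition of Theorem 1 implies that $m$ is finite, so **assume this from now on**. In the coordinates $s(x,y)a_tM$ we have $dm=k(x,y)\,d\mu^+d\mu^-dt$, where $k$ is positive and $\alpha$-Hölder for some $\alpha\in(0,1]$.

Let $\hat\nu$ be the normalization of $k\,d\mu^+d\mu^-$ on $U\times V$. It is invariant under the first return map. Let $\nu$ be its first marginal, which has support $Y=\overline{U\cap\Lambda}$. For $x\in Y$, let $\nu_x$ be the normalization of $k(x,\cdot)\mu^-|_V$.

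Write $\tau(x)$ for the first return time and $\bar\tau=\nu(\tau)$. By ergodicity, $m$ is the image of
$$\bar\tau^{-1}d\hat\nu\,dl\quad\text{on}\quad\{(x,y,l):0\le t(l)<\tau(x)\}\tag{8}$$
under $(x,y,l)\mapsto\Gamma s(x,y)l$.

By Poincaré recurrence, the sets $wU$ with $w\in\mathcal A^n$ cover $U$ up to a null set, and the sets $w^{-1}V$ likewise cover $V$. Their diameters tend to zero with $n$, so:

**(D)** Every open set meeting $Y$ contains some $wY$. Every open set meeting $\Lambda\cap V$ contains some $w^{-1}V$.

Put $p_w(x)=\nu_x(w^{-1}V)>0$ and $\bar p_w=\sup_Yp_w$. Invariance of $\hat\nu$ gives
$$w_*(\nu_x|_{w^{-1}V})=p_w(x)\,\nu_{wx}\tag{9}$$
for almost every $x$, and then for all $x\in Y$ by continuity. Together with the Hölder continuity of $k$, this gives
$$\sum_{w\in\mathcal A^n}p_w=1,\qquad p_{ww'}(x)=p_w(w'x)p_{w'}(x),\qquad\frac{p_w(x)}{p_w(x')}\le e^{Cd(x,x')^\alpha}.\tag{10}$$
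In particular $\nu(wU)\asymp\bar p_w$ and $\bar p_{ww'}\asymp\bar p_w\bar p_{w'}$.

## 4. SPR and return times

**Proposition 4.** *$F$ is SPR if and only if $\int e^{\varepsilon\tau}d\nu<\infty$ for some $\varepsilon\in(0,1]$, that is,*
$$\sum_{\gamma\in\mathcal A}\bar p_\gamma e^{\varepsilon t_\gamma}<\infty.\tag{11}$$

*Proof.* If (11) holds, apply (8) and (G4) to a large compact set containing the projection of $\Sigma$.

Now assume SPR. Fix a large $R$ and $\varepsilon_0>0$ with $\sum_{\Gamma_R}E(\gamma)e^{\varepsilon_0|\gamma|}<\infty$. Put $B=\bar B(o,R)$, and let $\mathcal O$ be the open set $\bigcup_{0<t<1}\Sigma a_t$.

Let $W$ be the set of $\gamma$ for which some segment from $B$ to $\gamma B$ projects to an orbit segment avoiding $\mathcal O$. Then $\mathcal A\subset W$. For a letter $\gamma$ we have $t_\gamma=|\gamma|+O(1)$, and $\bar p_\gamma\lesssim\mu^+(\gamma U)\lesssim E(\gamma)$ by (G3). It therefore suffices to prove that $\sum_WE(\gamma)e^{\varepsilon|\gamma|}<\infty$ for some $\varepsilon>0$.

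We first claim that
$$Z_n:=\sum_{\gamma\in W,\ n\le|\gamma|<n+1}E(\gamma)\longrightarrow0.$$
Fix an open set $\mathcal O'\Subset\mathcal O$ of positive measure. The shadows of the balls $\gamma B$ in this sum have bounded overlap. By exponential convergence of geodesics, a ray from $o$ into one of these shadows avoids $\mathcal O'$ during $[C,n-C]$. By (G1), $\mu^+$-almost every ray enters $\mathcal O'$ at arbitrarily large times. The claim follows from (G3).

Fix a large $\ell$. Cut the segment associated with $\gamma\in W$ as follows: run for time $\ell$, continue until the segment is in $\Gamma B$, and repeat. Split each piece at its last visit to $\Gamma B$ during the initial time $\ell$. This gives
$$\gamma=h_1h_1'\cdots h_qh_q'h'',$$
where $|h''|\le\ell+2R$ and every pair $(h,h')=(h_i,h_i')$ satisfies
$$h\in W,\quad|h|\le\ell+2R,\quad h'\in\Gamma_R,\quad|h|+|h'|\ge\ell-4R.$$
By (G2), $\sum_WE(\gamma)e^{\varepsilon|\gamma|}\le C_\ell\sum_{q\ge0}\Theta(\varepsilon)^q$. Here
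$$\Theta(\varepsilon)=C\sum_{(h,h')}E(h)E(h')e^{\varepsilon(|h|+|h'|)},$$
the sum is over all such pairs, and $C$ is independent of $\ell$.

We have $\Theta(0)\lesssim\sum_{n\le\ell+2R}Z_ne^{-\varepsilon_0(\ell-n)}$, which tends to 0 as $\ell\to\infty$. Fix $\ell$ with $\Theta(0)<1$. By dominated convergence, $\Theta(\varepsilon)<1$ for small $\varepsilon$. ∎

## 5. Non-integrability

Fix an $\mathrm{Ad}(L)$-invariant inner product on $\mathfrak l$ for which $\mathfrak m\perp\mathfrak a$ and $a_t$ has unit speed. The irreducible unitary representations of $L$ are $\pi=\sigma\otimes e^{i\xi t}$, with $\sigma\in\widehat M$ and $\xi\in\mathbb R$.

Let $|\pi|^2=|\sigma|^2+\xi^2$ be the Casimir eigenvalue. For an orthonormal basis $(Z_i)$ of $\mathfrak l$,
$$\sum_i|d\pi(Z_i)v|^2=|\pi|^2|v|^2.\tag{12}$$
Since $L$ is connected, $|\pi|>0$ unless $\pi$ is trivial.

For a word $u$, put $h_u(x,x')=c_u(x)^{-1}c_u(x')$. The $N^-$ factor of $y^{-1}x'$ is $(x'^{-1}\cdot y)^{-1}$. Hence (1) and (3) give, uniformly in $u$,
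$$h_u(x,x')=\exp\Big(\big[\mathrm{hor}(x'^{-1}\cdot y_u),\ \mathrm{hor}\,x-\mathrm{hor}\,x'\big]+O(d(x,x')^2)\Big).\tag{13}$$

**Lemma 5.** *There are a finite set of words $\mathcal B$ and $c_0\in(0,1/4)$ with the following property. Let $w$ be a word with $(1+|\pi|)\lambda_w\le c_0$. For each $b\in\mathcal B$, let $z_b\in Y$ be within $c_0\lambda_w$ of $wbY$, and let $u_b$ be a word ending in $b$. Let $z_0$ be one of the $z_b$. Then for every vector $v$ there are $z\in\{z_b\}$ and $u,u'\in\{u_b\}$ with*
$$|\pi(h_u(z,z_0))v-\pi(h_{u'}(z,z_0))v|\ge c_0|\pi|\lambda_w|v|.$$

*Proof.* First, $[\mathfrak n_1^-,\mathfrak n_1^+]$ spans $\mathfrak l$. Indeed, its Killing orthogonal in $\mathfrak l$ is an ideal of $\mathfrak l$ that centralizes $\mathfrak n_1^\pm$, hence $\mathfrak n^\pm$. It is therefore an ideal of the simple algebra $\mathfrak g$, and so is zero.

Let $y\in\bar D^-(r_0)$, and let $\omega$ be a unit linear form on $\mathfrak n_1^+$. By Zariski density, $x\mapsto\omega(\mathrm{hor}(y^{-1}\cdot x))$ takes distinct values at two points of $Y$. This persists when the points and $(y,\omega)$ are perturbed. By compactness and (D), there are a finite $\mathcal B$ and $c_1>0$ such that every function of this form has oscillation at least $c_1$ on every set meeting all $bY$, $b\in\mathcal B$.

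After enlarging $\mathcal B$ and decreasing $c_1$, the symmetric statement holds for the functions $y\mapsto\omega(\mathrm{hor}(x^{-1}\cdot y))$ and the sets $b^{-1}V$.

Consider the two uniformly bounded families
$$X_b=\lambda_w^{-1}(\mathrm{hor}\,z_b-\mathrm{hor}\,z_0),\qquad X'_{u,u'}=\mathrm{hor}(z_0^{-1}\cdot y_u)-\mathrm{hor}(z_0^{-1}\cdot y_{u'}).$$
If $c_0\le c_1/8$, every unit form has absolute value at least $c_1/4$ on some $X_b$, by (3). The same holds for the second family, because $y_{u_b}\in b^{-1}V$. So the symmetric convex hull of each family contains the ball of radius $c_1/4$.

By bilinearity and (12), some choice satisfies
$$|d\pi([X'_{u,u'},X_b])v|\ge c_2|\pi||v|,$$
with $c_2>0$ independent of $c_0$. By (13) and Taylor's formula, the difference in the lemma is at least
$$\big(c_2-C(1+|\pi|)\lambda_w\big)|\pi|\lambda_w|v|.$$
Take $c_0$ small. ∎

## 6. Transfer operators

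For a function $f$ on $Y$ with values in the space of $\pi$, define $\mathcal L_\pi$ by
$$\mathcal L_\pi^nf(x)=\sum_{u\in\mathcal A^n}p_u(x)\,\pi(c_u(x))^{-1}f(ux).$$
Write $\mathcal L$ when $\pi$ is trivial. Let $[f]_Z$ be the $\alpha$-Hölder seminorm on $Z\subset Y$, and put $\|f\|_\alpha=\|f\|_\infty+[f]_Y$.

For unitary $\pi$, the operator $\mathcal L_\pi$ does not increase the supremum norm. By (7), (10) and (13), for any $x_*\in Y$,
$$[\mathcal L_\pi^nf]_Z\le C_0\sum_{u\in\mathcal A^n}p_u(x_*)\Big((1+|\pi|)^\alpha\sup_{uZ}|f|+e^{-\alpha n}[f]_{uZ}\Big),\tag{14}$$
with a constant $C_0\ge1$ independent of $n$, $\pi$ and $Z$.

**Lemma 6.** *On $C^\alpha(Y)$, the operator $\mathcal L_\pi$ has spectral radius less than 1 for every nontrivial irreducible unitary $\pi$. The operator $\mathcal L$ has 1 as a simple eigenvalue, with projection $\Pi f=\nu(f)$, and has spectral radius less than 1 on $\ker\nu$. The same holds on $C^{\alpha/2}(Y)$.*

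*Proof.* By (14) and Hennion's theorem [H], these operators are power bounded and have essential spectral radius less than 1.

Suppose $\mathcal L_\pi f=\zeta f$ with $|\zeta|=1$ and $f\ne0$. If $|f|$ is maximal at $x$, it is maximal at every $ux$. So $|f|$ is constant, by (D). Strict convexity then gives $\pi(c_u(x))^{-1}f(ux)=\zeta^nf(x)$ for all $u\in\mathcal A^n$. Therefore
$$f(x)-\pi(h_u(x,x'))f(x')=O(\lambda_u^\alpha).$$
If $\pi$ is trivial, $f$ is constant. Otherwise, apply Lemma 5 with $v=f(z_0)$, with $w$ and the $z_b$ fixed, and with the $u_b$ increasingly long. This gives a contradiction. Finally, $\nu$ is $\mathcal L$-invariant, which identifies the projection. ∎

**Proposition 7.** *Assume (11). There are $C,\kappa,R_0>0$ such that, for every irreducible unitary $\pi$ with $R:=1+|\pi|\ge R_0$,*
$$\|\mathcal L_\pi^nf\|_\infty\le Ce^{-\kappa n}\|f\|_\alpha\qquad(n\ge C\log R).$$

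*Proof.* Fix a letter $\gamma_0$ and put
$$\Delta=t_{\gamma_0}+1,\qquad\rho=\tfrac12c_0^2e^{-\Delta},\qquad K=4C_0,\qquad\ell=\log(R/c_0).$$
Call a word $w$ *critical* if $\ell\le t_w\le\ell+\Delta$. Such a word satisfies $R\lambda_w\le c_0$, $\rho/R\le c_0\lambda_w$ and $c_0|\pi|\lambda_w\ge\rho$. Define local norms by
$$\|f\|_Z=\max\Big(\sup_Z|f|,\ \frac{[f]_Z}{KR^\alpha}\Big),\qquad f^*(x)=\|f\|_{Y\cap\bar B(x,\rho/R)}.$$
We will choose a large integer $N\ge4$, then a small $\eta>0$, and finally $R_0$.

**Step 1: one iteration.** Put $g=\mathcal L_\pi^Nf$. Let $Z\subset Y$ have diameter at most $1/R$, and fix $x_*\in Z$. Set
$$H_u=\|f\|_{uZ},\qquad H^2=\sum_{u\in\mathcal A^N}p_u(x_*)H_u^2.$$
By (10), each $p_u$ varies on $Z$ by a factor at most $1+\vartheta$, where $\vartheta=CR^{-\alpha}$. For large $N$ we have $\operatorname{diam}uZ\le e^{-N}/R\le\rho/R$. Hence $H_u\le f^*(ux)$ for $x\in Z$, and
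$$H^2\le(1+\vartheta)\,\mathcal L^N(f^{*2})(x).$$
Cauchy–Schwarz gives $|g|^2\le(1+\vartheta)H^2$ on $Z$. For large $N$, (14) gives $[g]_Z\le KR^\alpha H/2$. Taking $Z$ to be a ball, we obtain
$$g^{*2}\le(1+\vartheta)^2\mathcal L^N(f^{*2})\quad\text{on }Y.\tag{15}$$

**Step 2: cancellation.** We claim that for every critical $w$ there is $b\in\mathcal B$ with
$$g^{*2}\le(1-\eta)(1+\vartheta)^2\mathcal L^N(f^{*2})\quad\text{on }wbY.\tag{16}$$

Take for $Z$ the closed $\rho/R$-neighbourhood of $wY$ in $Y$. Its diameter is at most $1/R$. If the claim fails, Step 1 shows that $H>0$ and that, for each $b$, some $z_b$ within $\rho/R$ of $wbY$ has $|g(z_b)|^2>(1-\eta)H^2$.

Put $v_u(z)=\pi(c_u(z))^{-1}f(uz)$, and assume $\vartheta\le\eta$. At each $z=z_b$, the variance identity gives
$$\sum_up_u(z)\Big(|v_u(z)-g(z)|^2+H_u^2-|v_u(z)|^2\Big)=\sum_up_u(z)H_u^2-|g(z)|^2\le2\eta H^2.$$
Note that $H_u\ge|v_u(z)|$ for every $u$.

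For each $b$, fix a word $u_b\in\mathcal A^N$ ending in $b$. These finitely many words have $p_u\ge q_N>0$. Put $\eta'=(2\eta/q_N)^{1/2}$. For small $\eta$ and $u\in\{u_b\}$, we get
$$|v_u(z)-g(z)|\le\eta'H,\qquad H_u\le2H.$$
Thus $|f(uz)-f(uz_0)|\le2Ke^{-\alpha N}H$ for $z,z_0\in\{z_b\}$, and so
$$|g(z)-\pi(h_u(z,z_0))g(z_0)|\le(2\eta'+2Ke^{-\alpha N})H.$$
Apply Lemma 5 to $v=g(z_0)$, which has norm at least $H/2$. It gives $\rho/2\le4\eta'+4Ke^{-\alpha N}$. This is false if $N$ is large and then $\eta$ is small. The claim follows.

**Step 3: iteration.** Put $f_j=\mathcal L_\pi^{jN}f$. Let $G_j$ be the union, over critical $w$, of the sets $wbY$ given by Step 2 for $f_j$.

Fix $x\in Y$ and $n\ge\ell$. Choose a random word $\gamma_1\cdots\gamma_{nN}$, giving each word $u$ probability $p_u(x)$. Iterating (15) and (16) yields
$$f_n^*(x)^2\le(1+\vartheta)^{2n}\|f\|_\alpha^2\ \mathbb E(1-\eta)^J,\tag{17}$$
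where
$$J=\#\{1\le j\le n:\ \gamma_{jN+1}\cdots\gamma_{nN}x\in G_{j-1}\}.$$

Reveal the letters from left to right. By (10), a prefix $w$ has probability $\asymp\bar p_w$. So, given any prefix, a prescribed continuation $u$ that fits within the total length has conditional probability $\asymp\bar p_u$.

Put $t_i=t_{\gamma_1\cdots\gamma_i}$, $t_0=0$ and $d_j=t_{jN}-t_{(j-1)N}$. Note that $t_{i+1}-t_i\ge9$. By (7) and (11), we can fix an integer $Q\ge2$, independent of $R$, such that
$$\mathbb E\big(e^{\varepsilon d_j1_{d_j>Q}}\mid\gamma_1,\dots,\gamma_{(j-1)N}\big)\le e^{\varepsilon/2}.$$
By Markov's inequality, outside an event of probability at most $e^{-\varepsilon n/2}$ we have
$$\sum_{j\le n}d_j1_{d_j>Q}\le n.\tag{18}$$

**Step 4: cancellation occurs often.** Let $n_0$ be $Q+2$ plus the maximal length of a word in $\mathcal B$. Take $R_0$ so large that $\ell>n_0$. Call an index $i$ *ready* if, for some $j\ge1$,
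$$\ell-Q-1\le t_i-t_{jN}\le\ell-1.$$
This depends only on the first $i$ letters.

If $i$ is ready, the word $w_0=\gamma_{jN+1}\cdots\gamma_i$ has $\ell-Q-2\le t_{w_0}\le\ell$. Appending at most $Q+2$ copies of $\gamma_0$ makes it critical. Appending the corresponding word $b$ for $f_{j-1}$ then ensures that $j$ is counted in $J$. If $i\le nN-n_0$, this continuation has conditional probability at least a constant $q>0$ independent of $R$.

Suppose $i$ is not ready. Then $t_i-\ell+1$ is either nonpositive or lies in an interval $(t_{(j-1)N},t_{jN}]$ with $d_j>Q$. The first case accounts for at most $\ell$ indices, and each such interval for at most $d_j$ indices. Under (18), at most $\ell+n\le2n$ indices are not ready. Hence at least $n$ indices $i\le nN-n_0$ are ready.

Make a trial at the first such index, then at the first such index at least $n_0$ later, and so on. A trial succeeds if the prescribed continuation occurs. Its outcome is known before the next trial. Different trials concern different $j$, since $9n_0>Q$. Under (18) there are at least $n/n_0$ trials. Successive conditioning gives
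$$\mathbb E(1-\eta)^J\le e^{-\varepsilon n/2}+(1-q\eta)^{n/n_0}.$$
For large $R_0$, this decay dominates the factor $(1+\vartheta)^{2n}$ in (17). Powers not divisible by $N$ are handled by $\|\mathcal L_\pi f\|_\infty\le\|f\|_\infty$. ∎

Now let $\pi_{\sigma,z}=\sigma\otimes e^{zt}$ for $z\in\mathbb C$, and write $\mathcal L_{\sigma,z}$ for the corresponding operator. Under (11), it is holomorphic on $\operatorname{Re}z>-\varepsilon$ as an operator on $C^\alpha(Y)$.

**Corollary 8.** *Assume (11). There are $C$ and $\kappa_1\in(0,\varepsilon/2)$ with the following property. For all $\sigma$ and $f\in C^\alpha$, the $C^0$-valued function $(I-\mathcal L_{\sigma,z})^{-1}f$ continues meromorphically from $\operatorname{Re}z>0$ to a neighbourhood of $|\operatorname{Re}z|\le\kappa_1$. Its only possible pole is simple, at $z=0$ for trivial $\sigma$, with residue $\nu(f)/\bar\tau$. In this strip, away from the pole, its norm is at most $C(1+|\sigma|+|z|)^C\|f\|_\alpha$.*

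*Proof.* Suppose $R=1+|\pi_{\sigma,i\xi}|\ge2R_0$. On the disc $|z-i\xi|\le\varepsilon/2$ we have $\|\mathcal L_{\sigma,z}^nf\|_\infty\le C_1^n\|f\|_\infty$, with $C_1$ uniform. On the vertical diameter, Proposition 7 applies for $n\ge C\log R$.

Apply the two-constants theorem in each half-disc. It gives
$$\|\mathcal L_{\sigma,z}^nf\|_\infty\le Ce^{-\kappa n/2}\|f\|_\alpha$$
on a smaller disc whose radius is independent of $\sigma,\xi,n$. The Neumann series converges there, and its first $C\log R$ terms contribute a power of $R$.

There remain finitely many $\sigma$ and a compact range of $\xi$. For these use Lemma 6 and analytic perturbation theory. For trivial $\sigma$, the leading eigenvalue near $z=0$ is $1-\bar\tau z+O(z^2)$. ∎

## 7. Proof that (a) implies (b)

By Proposition 4, (11) holds. First let $\psi$ be bounded and Lipschitz, and let $\phi$ have bounded left-invariant derivatives up to a large fixed order. Normalize both norms to be at most 1.

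Define the stable averages
$$\Phi(x,l)=\int_V\phi(\Gamma s(x,y)l)\,d\nu_x(y).$$
Let $\theta$ be smooth, equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. Put $\Phi^-(x,l)=\theta(t(l))\Phi(x,l)$. Equations (2) and (9) give the renewal equation
$$\Phi^-(x,l)-\sum_{\gamma\in\mathcal A}p_\gamma(x)\,\Phi^-(\gamma x,c_\gamma(x)l)=\Psi(x,l),\tag{19}$$
where
$$\Psi(x,l)=\sum_{\gamma\in\mathcal A}\big[\theta(t(l))-\theta(t(l)+\tau_\gamma(x))\big]\int_{\gamma^{-1}V}\phi(\Gamma s(x,y)l)\,d\nu_x(y).$$

The function $\Psi$ vanishes for $t(l)\ge1$, and only letters with $t_\gamma\ge-t(l)-1$ contribute to it. For $t(l)\le1$ the integrand is uniformly Lipschitz in $x$, because $s(x,y)^{-1}s(x',y)\in LN^+$ and $\mathrm{Ad}(l^{-1})$ is bounded on $\mathfrak l\oplus\mathfrak n^+$. The same applies after differentiating in $l$. If $\Delta_L$ is the Laplacian of $L$, (11) therefore gives
$$\|(1-\Delta_L)^j\Psi(\cdot,l)\|_\alpha\le C_je^{\varepsilon t(l)}\|\phi\|_{C^{2j+1}}.$$
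Consequently
$$\widehat\Psi(\sigma,z)=\int_L\Psi(\cdot,l)\,\pi_{\sigma,z}(l)\,dl$$
is holomorphic for $\operatorname{Re}z>-\varepsilon$. On $|\operatorname{Re}z|\le\varepsilon/2$ its $C^\alpha$ norm is $O((1+|\sigma|+|z|)^{-2j})$.

For $\operatorname{Re}z>0$, transforming (19) gives $\widehat{\Phi^-}=(I-\mathcal L_{\sigma,z})^{-1}\widehat\Psi$. Fourier inversion on $L$ gives
$$\Phi^-(x,l)=\sum_\sigma\frac{\dim\sigma}{2\pi i}\int_{\operatorname{Re}z=\kappa_1}\operatorname{tr}\Big(\pi_{\sigma,z}(l)^{-1}\widehat{\Phi^-}(\sigma,z)(x)\Big)dz.$$
The dimensions and the number of the $\sigma$ grow polynomially in $|\sigma|$. For large $j$, Corollary 8 lets us move the contour to $\operatorname{Re}z=-\kappa_1$. The residue is a bounded constant $c(\phi)$, independent of $(x,l)$. Hence, uniformly in $x\in Y$,
$$\Phi(x,l)=c(\phi)+O(e^{\kappa_1t(l)})\qquad(t(l)\le0).\tag{20}$$

The correlation at time $2t$ equals $\int\phi(ga_{-t})\psi(ga_t)\,dm$. Compute it using (8). Since $s(x,y)\in xN^-$, we may replace $\psi(\Gamma s(x,y)la_t)$ by $\psi(\Gamma xla_t)$ with error $O(e^{-t})$. The correlation is thus
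$$\frac1{\bar\tau}\int\!\!\int_{0\le t(l)<\tau(x)}\Phi(x,la_{-t})\,\psi(\Gamma xla_t)\,dl\,d\nu(x)+O(e^{-t}).$$
The region $t(l)>t/2$ has measure $O(e^{-\varepsilon t/2})$. On its complement use (20). Undoing the replacement of $\psi$, we obtain $c(\phi)m(\psi)+O(e^{-\kappa_1t/2})$. Taking $\psi=1$ shows that $c(\phi)=m(\phi)$.

For Hölder functions, convolve on the right with a smooth bump of width $h$. This changes them by $O(h^\beta)$ and gives $C^k$ norms $O(h^{-k})$, regardless of the injectivity radius. Taking $h=e^{-ct}$ with $c$ small proves (b). ∎

Clearly (b) implies (c).

## 8. Proof that (c) implies (a)

Section 3 and Lemma 6 used only the finiteness of $m$, so they remain available. Below, $\kappa\in(0,\alpha]$ may decrease from line to line.

By smoothing, (c) gives exponential mixing for Hölder functions supported in a fixed compact set. Unadorned norms below are Riemannian Hölder norms of exponent $\alpha/2$.

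**Step 1: equidistribution of stable leaves.** We use Margulis's thickening argument. Let $\chi$ be supported in $\bar D^-(2r)$, and let $\phi$ be supported in a fixed compact subset of $\Gamma\backslash G/M$. We claim that, uniformly in $x_0\in Y$,
$$\int\chi(y)\,\phi(\Gamma s(x_0,y)a_{-t})\,d\mu^-(y)=\mu^-(\chi)m(\phi)+O(e^{-\kappa t}\|\chi\|\|\phi\|).\tag{21}$$

There is a small smooth function $\varrho$ with $s(x,y)a_{\varrho(x,y)}\in s(x_0,y)N^+M$. Fix a Lipschitz bump $\chi_0\ge0$ on $D^+(r)$ with $\mu^+(\chi_0)=1$. Let $\omega_h\ge0$ be a bump on $(-h,h)$ of integral 1. On the flow box put
$$\psi(\Gamma s(x,y)a_{\varrho(x,y)+t'}M)=\chi_0(x)\chi(y)\omega_h(t')/k(x,y).$$
Then $m(\psi)=\mu^-(\chi)$ and $\|\psi\|\lesssim h^{-2}\|\chi\|$.

The backward flow contracts $N^+$-orbits. So $\int\psi(g)\phi(ga_{-t})\,dm$ differs from the left side of (21) by $O((h+e^{-t})^{\alpha/2}\|\chi\|\|\phi\|)$. Apply mixing and take $h=e^{-ct}$ with $c$ small. This proves (21).

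**Step 2: the renewal operators.** Fix $\omega\in C_c^\infty(0,1)$ with $\omega\ge0$ and $\int\omega=1$. Define
$$\mathcal R_tf(x)=\sum_{w\in S\cup\{e\}}p_w(x)f(wx)\,\omega(\tau_w(x)-t),\qquad\mathcal E_t=\mathcal R_t-\Pi/\bar\tau.$$

Let $f\ge0$ belong to $C^\alpha(Y)$, and extend it to a nonnegative $\alpha$-Hölder function on $N^+$ with the same norm. Put
$$\phi_f(\Gamma s(x,y)a_{t'}M)=f(x)1_U(x)1_V(y)\omega(t'),$$
with $\phi_f=0$ off the flow box. Then $m(\phi_f)=\nu(f)/\bar\tau$. By (6), for $t\ge0$ and $x_0\in Y\cap U$,
$$\mathcal R_tf(x_0)=\int1_V(y)\,\phi_f(\Gamma s(x_0,y)a_{-t})\,d\nu_{x_0}(y).$$
Bound the three indicator functions above and below using Lemma 3, and apply (21). The error is $O((2^{-j}+100^{3j}e^{-\kappa t})\|f\|_\alpha)$. Take $j$ to be a small multiple of $t$. By continuity in $x_0$ and linearity in $f$,
$$\|\mathcal E_tf\|_\infty\le Ce^{-\kappa t}\|f\|_\alpha\qquad(f\in C^\alpha(Y)).\tag{22}$$

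**Step 3: decay in operator norm.** Return times are at least 9 apart, so $\sum_{|t_w-t|\le2}\bar p_w\le C$. With (7) and (10), this gives the following bound for the Hölder seminorms of exponent $\beta\in\{\alpha,\alpha/2\}$:
$$\|\mathcal R_tf\|_\infty+[\mathcal R_tf]_\beta\le C\|f\|_\infty+Ce^{-\beta t}[f]_\beta.\tag{23}$$

Let $f$ be real with $\|f\|_{\alpha/2}\le1$, and put $h=e^{-\kappa t/2}$. Define
$$f_1(x)=\inf_{x'\in Y}\big(f(x')+h^{-1}d(x,x')^\alpha\big),\qquad f_2=f-f_1.$$
Then $\|f_1\|_\alpha\lesssim h^{-1}$, $\|f_2\|_\infty\le h$ and $[f_2]_{\alpha/2}\lesssim1$.

By (22) and (23), $\mathcal E_tf_1$ has supremum norm $O(h)$ and bounded $C^\alpha$ norm. By interpolation its $C^{\alpha/2}$ norm is $O(h^{1/2})$. By (23), $\|\mathcal E_tf_2\|_{\alpha/2}\lesssim h+e^{-\alpha t/2}$. Thus
$$\|\mathcal E_t\|_{C^{\alpha/2}\to C^{\alpha/2}}\le Ce^{-\kappa t/4}.\tag{24}$$

**Step 4: the Laplace transform in two ways.** Write $\mathcal L_z$ for $\mathcal L_{\sigma,z}$ with $\sigma$ trivial. A priori it is defined only for $\operatorname{Re}z\ge0$. For $\operatorname{Re}z>0$, summing over words gives
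$$\int_{-1}^\infty e^{-zt}\mathcal R_t\,dt=\Big(\int e^{zt}\omega(t)\,dt\Big)(I-\mathcal L_z)^{-1}.$$
On the other hand, (24) continues the left side meromorphically across $\operatorname{Re}z=0$. Hence
$$(I-\mathcal L_z)^{-1}=\frac{\Pi}{\bar\tau z}+\mathcal H(z),$$
where $\mathcal H$ is holomorphic near 0, with values in the bounded operators on $C^{\alpha/2}(Y)$.

Put $\mathcal D(z)=z\Pi+I-\Pi$ and $\mathcal W(z)=\Pi/\bar\tau+\mathcal H(z)\mathcal D(z)$. For small $z$ with $\operatorname{Re}z>0$,
$$(I-\mathcal L_z)\mathcal W(z)=\mathcal D(z).$$
Letting $z\downarrow0$ gives $(I-\mathcal L)\mathcal W(0)=I-\Pi$. Also $\mathcal W(0)1=1/\bar\tau$.

Thus $\mathcal W(0)$ is triangular with respect to $\mathbb C1\oplus\ker\nu$. By Lemma 6, its diagonal blocks are $1/\bar\tau$ and $((I-\mathcal L)|_{\ker\nu})^{-1}$, so it is invertible. Therefore
$$\mathcal L_z=I-\mathcal D(z)\mathcal W(z)^{-1}$$
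extends holomorphically to a neighbourhood of 0. So does
$$\nu(\mathcal L_z1)=\int e^{-z\tau}\,d\nu.$$

By Landau's theorem, the Laplace transform of a positive measure on $[0,\infty)$ is singular at its abscissa of convergence. That abscissa is therefore negative, and $\int e^{\varepsilon\tau}d\nu<\infty$ for some $\varepsilon>0$. Proposition 4 shows that $F$ is SPR. This completes the proof of Theorem 1. ∎
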